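\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proc}{Algorithm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\mh}{\widehat{m}}
\newcommand{\gh}{\widehat{g}}
\newcommand{\st}{\widetilde{s}}
\newcommand{\ks}{\kappa_{\mathrm{sel}}}
\newcommand{\ka}{\kappa_{\mathrm{agg}}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\sgn}{sgn}

\title{Optimal Leading Constants in Model Selection\\ for General Losses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Oracle inequalities with a leading constant close to one are the benchmark of
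model selection for least squares. For other losses, such as the $L^p$ and
Hellinger distances, the known constants are much larger. We determine the best
possible constant for every continuous integral loss, in regression with a
random design and bounded heteroscedastic noise. There is one constant for
selecting a candidate and one for unrestricted estimators. Each solves an
explicit extremal problem on the loss, and each is attained by a data-driven
algorithm whose remainder is logarithmic in the number of candidates. Both equal
one if and only if the loss is the excess risk of a contrast.

The method also applies to density estimation, where the optimal constants for
the squared Hellinger distance are $2+\sqrt2$ and $2$. For kernel estimation in
$L^1$, we prove that no data-driven bandwidth is asymptotically optimal for all
densities, which answers a question of Devroye and Lugosi, and that the best
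universal constant over all estimators is exactly $2$.
\end{abstract}

\section{Introduction}

Penalization is the classical way to choose among statistical models: one
minimizes the empirical risk plus a complexity term, as in AIC \citep{Aka73} or
Mallows' $C_p$ \citep{Mal73}. Its performance is stated as an oracle inequality,
which bounds the loss of the chosen estimator by $C$ times the smallest loss in
the family, plus a remainder. A procedure is \emph{efficient} if the leading
constant $C$ can be taken arbitrarily close to one.

For least squares, efficiency has long been known \citep{Shi81,Li87}.
\citet{BM07} showed how to reach it with a penalty calibrated from the data.
\citet{AM09} extended this ``slope heuristics'' to regressograms with a random
design and heteroscedastic non-Gaussian noise, and conjectured that it applies
beyond least squares; see \citet{Sau13}, \citet{NS17} and the survey of
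\citet{Arl19} for later work. This paper answers a question that comes before
calibration. \emph{For which losses does an efficient procedure exist at all,
and what is the best leading constant when it does not?}

\medskip

The results just cited concern the excess risk of a contrast, so that
differences of losses can be estimated without bias. The $L^1$, $L^p$ and
Hellinger losses are not of this form. For them, a separate theory has been built
on tests and pairwise comparisons. It gives the constant $3$ in $L^1$
\citep{Yat85,DL01} and for $L^p$ norms \citep{Gol09}, and larger constants for
the Hellinger distance \citep{Bir06,Bar11}. Other losses and norms are treated by
\citet{Bar21}, \citet{JN21} and \citet{LMR25}.

To our knowledge, the optimal constant has been found for only one such loss,
total variation between densities. It is $3$ for selection and $2$ for
unrestricted estimators \citep{MS08,BKM19}, and \citet{BBEKM21} reach $2$ with a
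remainder that is optimal up to logarithmic factors. For the squared Hellinger
distance, even the case of two candidates has a gap: the test of \citet{Bar11}
gives $3+2\sqrt2$, and the lower bound of \citet{MBS25} is $2+\sqrt2$. The
question also arises for a single smoothing parameter. Cross-validation finds an
asymptotically optimal bandwidth in $L^2$ for every bounded density
\citep{Sto84}. In $L^1$, \citet{DL96} obtained the constant $3$ for every
density, and left open whether $1$ is possible.

\medskip

We attach two numbers $\ka\le\ks$ to each loss (Definition~\ref{def.kappa}) and
prove that they are the optimal leading constants for unrestricted estimators and
for selection (Theorems~\ref{thm.lower} and~\ref{thm.upper}). No assumption is
made on the design, on the smoothness of the regression function or on the shape
of the noise level. This has four consequences.
\begin{itemize}
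\item Efficient procedures exist exactly for the excess risks of contrasts
(Theorem~\ref{thm.bregman}).
\item For $L^p$ norms, the constant $3$ is not optimal when $1<p<\infty$. The
optimal constants are attained with fast remainders (Theorem~\ref{thm.Lp}).
\item In density estimation, the optimal constants for the squared Hellinger
distance are $2+\sqrt2$ and $2$, for any number of candidates. The constant $2$
in $L^1$ holds with no extra logarithmic factor (Theorem~\ref{thm.density}).
\item Efficient bin-width selection for regressograms is impossible in $L^p$
unless $p=2$, and the question of Devroye and Lugosi has a negative answer
(Theorem~\ref{thm.fixed}).
\end{itemize}

The algorithm replaces each response by a sequential forecast, and then minimizes
a penalized empirical criterion computed from the forecasts. Three of its
ingredients are borrowed. The forecasts follow the defensive forecasting
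principle of \citet{VTS05}, with tests indexed by the candidates as in
multicalibration and omniprediction \citep{HKRR18,GKRSW22}. The criterion comes
from the construction of a potential by \citet{Roc66}. The lower bounds use a
collision argument of the kind employed by \citet{BKM19}. What is new is the
duality that makes the two sides match for every loss.

Section~\ref{sec.frame} describes the framework and defines the two constants.
Section~\ref{sec.algo} gives the algorithm, and Section~\ref{sec.theory} the
theoretical results. Appendix~\ref{sec.proofs} contains the proofs.

\section{Framework}\label{sec.frame}

\subsection{Regression with a general loss}

We observe independent copies $(X_1,Y_1),\dots,(X_n,Y_n)$ of a pair $(X,Y)$ with
values in $\mathcal X\times[0,1]$. The law $\mu$ of $X$ and the regression
function $s(x)=\E[Y\mid X=x]$ are unknown. The loss of a function
$t:\mathcal X\to[0,1]$ is
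\[ L(t):=\int \ell\bigl(t(x),s(x)\bigr)\,\mu(dx)\enspace, \]
where $\ell(u,w)\ge0$ is the cost of answering $u$ when the truth is $w$. For
instance, $\ell(u,w)=|u-w|^p$ gives $L(t)=\norm{t-s}_p^p$.

\subsection{Ideal model selection}

Let $(t_m)_{m\in\M}$ be a family of $M\ge2$ candidates. They are deterministic,
or they are estimators computed from another part of the sample, in which case
all statements hold conditionally on that part. We look for inequalities
\[ L(\st)\le C\min_{m\in\M}L(t_m)+R_n\enspace, \]
where $R_n\to0$ uniformly over the law of the data. We speak of \emph{selection}
when $\st=t_{\mh}$ is one of the candidates, and of \emph{aggregation} when
$\st$ is unrestricted.

For the quadratic loss, everything rests on the identity
\begin{equation}\label{eq.quad}
(u-w)^2-(v-w)^2=(u-g)^2-(v-g)^2+2(v-u)(w-g)\enspace,
\end{equation}
valid for every $g$. The unknown $w$ enters the right-hand side linearly, so it
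can be replaced by $Y$. We need the best substitute for \eqref{eq.quad} when the
loss is arbitrary.

\subsection{The two constants}

The following informal argument suggests the answer. Suppose that $s$ oscillates
so fast that no two design points fall in the same oscillation. Near a point $x$,
the values of $s$ look like a random variable $W$. With binary responses, the
data reveal $g=\E W$ and nothing else about $W$. An estimator has to answer $g$,
because $W$ may be constant, whereas a candidate may happen to use the value $v$
that suits $W$ best. A selection rule is more constrained. If the candidates form
a cycle in which each one is beaten by the next for some invisible $W$, then none
of them is safe.

\begin{definition}\label{def.kappa}
Let $\ka$ be the smallest $C\in[1,\infty]$ such that
\begin{equation}\label{eq.ka}
\E\,\ell(\E W,W)\le C\,\E\,\ell(v,W)
\end{equation}
for every $v\in[0,1]$ and every random variable $W$ in $[0,1]$. Let $\ks$ be the
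smallest $C\in[1,\infty]$ such that
\begin{equation}\label{eq.ks}
\sum_{j\in\mathbb Z/k\mathbb Z}\E\,\ell(u_{j-1},W_j)\le
C\sum_{j\in\mathbb Z/k\mathbb Z}\E\,\ell(u_j,W_j)
\end{equation}
for every $k\ge1$, all $u_j\in[0,1]$, and all random variables $W_j$ in $[0,1]$
that have a common mean. A constant is infinite if no finite $C$ works.
\end{definition}

Taking $k=2$, $u_0=W_0=\E W$ and $(u_1,W_1)=(v,W)$ shows that $\ka\le\ks$. The
following values are established below.
\begin{center}
\begin{tabular}{c|cccc}
$\ell(u,w)$ & $(u-w)^2$ & $|u-w|$ & $|u-w|^p$, $p>1$ & $(\sqrt u-\sqrt w)^2$\\
\hline
$\ka$ & $1$ & $2$ & see \eqref{eq.franchetti} & $2$\\
$\ks$ & $1$ & $3$ & at most $3^{|p-2|}$ & $2+\sqrt2$
\end{tabular}
\end{center}

\section{A data-driven algorithm}\label{sec.algo}

\subsection{The general algorithm}

The substitute for \eqref{eq.quad} is the following.

\begin{definition}
Let $C\ge1$, $\eta>0$ and $r\ge0$. A \emph{selection certificate} is a pair of
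functions $\phi(u,g)$ and $\lambda(u,v,g)$, Borel for each fixed $g$, with the
following property. Writing $\rho=\phi(u,g)-\phi(v,g)$, we have
$\eta|\lambda|\le1/2$, $\eta|\rho|\le1/2$ and, for all $u,v,g,w\in[0,1]$,
\begin{equation}\label{eq.S}
\ell(u,w)-C\ell(v,w)+4\eta(\lambda^2+\rho^2)\le\rho+\lambda\,(w-g)+r\enspace.
\end{equation}
An \emph{aggregation certificate} is a function $\lambda(v,g)$, Borel for each
fixed $g$, such that $\eta|\lambda|\le1/2$ and
\begin{equation}\label{eq.A}
\ell(g,w)-C\ell(v,w)+4\eta\lambda^2\le\lambda\,(w-g)+r\enspace.
\end{equation}
A certificate is \emph{continuous} if its functions are continuous in $g$.
\end{definition}

Fix weights $\Delta_m$ with $\sum_m e^{-\Delta_m}\le1$, for instance
$\Delta_m=\ln M$.

\begin{proc}[Selection from forecasts]\label{alg.sel}
Take a continuous selection certificate.
\begin{enumerate}
\item Give each pair $(m,m')$ the capital $\pi_{m,m'}=e^{-\Delta_m-\Delta_{m'}}$.
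\item For $i=1,\dots,n$, put
\[ S_i(x,g):=\sum_{m,m'}\pi_{m,m'}\,\lambda\bigl(t_m(x),t_{m'}(x),g\bigr)\enspace. \]
Let $\gh_i(x)$ be the smallest $g\in[0,1]$ with $S_i(x,g)\le0$, or $1$ if there
is none. With $\widehat Y_i:=\gh_i(X_i)$, multiply each $\pi_{m,m'}$ by
$1+\eta\,\lambda\bigl(t_m(X_i),t_{m'}(X_i),\widehat Y_i\bigr)(Y_i-\widehat Y_i)$.
\item Select
\[ \mh\in\arg\min_{m\in\M}\Bigl\{\frac1n\sum_{i=1}^n
\phi\bigl(t_m(X_i),\widehat Y_i\bigr)+\frac{2\Delta_m}{\eta n}\Bigr\}\enspace. \]
\end{enumerate}
\end{proc}

\begin{proc}[Aggregation from forecasts]\label{alg.agg}
Take a continuous aggregation certificate. Run steps 1 and 2 with one capital
$\pi_m=e^{-\Delta_m}$ per candidate and with the functions $\lambda(t_m(x),g)$.
Return $\st:=n^{-1}\sum_i\gh_i$.
\end{proc}

Each round is a one-dimensional root search, and $\mu$ is never used.

\begin{proposition}[Correctness]\label{pro.algo}
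For every $\xi>0$, each of the following holds with probability at least
$1-e^{-\xi}$, for Algorithms~\ref{alg.sel} and~\ref{alg.agg} respectively:
\begin{align*}
L(t_{\mh})&\le\min_{m\in\M}\Bigl\{C\,L(t_m)+\frac{3\Delta_m+\xi}{\eta n}\Bigr\}+r\enspace,\\
\frac1n\sum_{i=1}^nL(\gh_i)&\le\min_{m\in\M}\Bigl\{C\,L(t_m)+\frac{\Delta_m+\xi}{\eta n}\Bigr\}+r\enspace.
\end{align*}
\end{proposition}

If $\ell$ is convex in its first argument, the second bound applies to $L(\st)$.
Otherwise one returns $\gh_I$ with $I$ uniform on $\{1,\dots,n\}$, and the bound
applies on average over $I$. Integrating in $\xi$ gives bounds in expectation.

\subsection{Computation of a certificate}\label{sec.cert}

Assume $\kappa:=\ks<\infty$. For $g\in[0,1]$, define
\begin{align}
H_g(u,v)&:=\sup_{W:\ \E W=g}\E\bigl[\ell(u,W)-\kappa\,\ell(v,W)\bigr]\enspace,\notag\\
\phi(u,g)&:=\sup\Bigl\{\sum_{j=1}^kH_g(u_{j-1},u_j):\ k\ge1,\ u_0=u,\ u_k=g\Bigr\}\enspace,
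\label{eq.phi}\\
D(w)&:=\ell(u,w)-\kappa\,\ell(v,w)-\phi(u,g)+\phi(v,g)\enspace,\notag\\
\lambda^*(u,v,g)&:=\sup_{w>g}\frac{D(w)}{w-g}\enspace,\label{eq.lambda}
\end{align}
with $\sup\emptyset=-\infty$. For aggregation, take $\kappa=\ka$ and
$D(w)=\ell(g,w)-\kappa\,\ell(v,w)$. Appendix~\ref{pr.upper} shows that a
truncation of $\lambda^*$ yields a certificate with $C=\kappa$.

Any certificate can be made continuous at an arbitrarily small cost in $r$. Keep
its values at $g\in\{0,1/N,\dots,1\}$ and interpolate linearly. Averaging
\eqref{eq.S} over two neighbouring nodes, and using the convexity of the square,
shows that $r$ increases by at most $\sup|\lambda|/N$. For \eqref{eq.A}, one must
also add the largest oscillation of $\ell(\cdot,w)$ over intervals of length
$1/N$, which tends to zero when $\ell$ is continuous.

\subsection{The density estimation framework}\label{sec.dens}

Suppose instead that $X_1,\dots,X_n$ have density $s$ with respect to a known
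measure $\mu$, and that the candidates are probability densities. The algorithms
need three changes. The forecast $\gh_i(x)$ is the smallest $g\in[0,\infty)$ with
$S_i(x,g)\le0$. With $\psi=\lambda(t_m,t_{m'},\gh_i)$, the capital $\pi_{m,m'}$
is multiplied by
\[ 1+\eta\Bigl(\psi(X_i)-\int\psi\,\gh_i\,d\mu\Bigr)\enspace. \]
Finally, $\phi(t_m(X_i),\widehat Y_i)$ is replaced in the criterion by
$\int\phi(t_m,\gh_i)\,d\mu$. Appendix~\ref{pr.density} gives explicit functions
$\phi$ and $\lambda$ for the Hellinger loss. For the $L^1$ loss it uses a simpler
variant, in which $\gh_i(x)$ is a weighted quantile of the numbers $t_m(x)$.

\section{Theoretical results}\label{sec.theory}

\subsection{Main assumptions}

In regression we make two assumptions.
\begin{enumerate}
\item[\textbf{(Ab)}] The responses and the candidates take values in $[0,1]$.
\item[\textbf{(Al)}] The function $\ell:[0,1]^2\to[0,\infty)$ is continuous, and
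$\ell(u,w)=0$ if and only if $u=w$.
\end{enumerate}
Throughout, $\xi>0$ is a confidence parameter and $d:=\ln M+\xi$.

\subsection{Minimal leading constants}

\begin{theorem}\label{thm.lower}
Assume \textbf{(Al)}. Let $X$ be uniform on $[0,1]$ and $Y\in\{0,1\}$.
\begin{enumerate}
\item[(i)] If $1\le C<\ks$, there exist $\delta>0$ and a finite family of step
functions with the following property. For every $n$ and every selection rule,
possibly randomized, some regression function satisfies
\[ \Prob\Bigl(L(t_{\mh})\ge C\min_mL(t_m)+\delta\Bigr)\ge\delta\enspace. \]
\item[(ii)] If $1\le C<\ka$, there exist $\delta>0$ and two constant candidates
with the following property. For every $n$ and every estimator $\st$ with values
in $[0,1]$, possibly randomized, some regression function satisfies
$\E L(\st)\ge C\min_mL(t_m)+\delta$.
\end{enumerate}
\end{theorem}

Here $\delta$ does not depend on $n$, so a smaller leading constant cannot be
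bought with a larger vanishing remainder. When $\ka=\infty$, no oracle inequality
holds with any constant. This happens for $|u-w|^p$ with $p<1$: take $v=0$ and a
Bernoulli variable $W$ with a small mean.

\subsection{Optimal oracle inequalities}

\begin{theorem}\label{thm.upper}
Assume \textbf{(Ab)} and \textbf{(Al)}. Let $\varepsilon\ge0$ and
$B\ge\max\ell$ satisfy
\begin{equation}\label{eq.mod}
|\ell(u,w)-\ell(u,w')|\le\varepsilon+B|w-w'|\qquad\text{for all }u,w,w'\enspace.
\end{equation}
If $\kappa=\ks$ is finite, there is a certificate for which
Algorithm~\ref{alg.sel} satisfies, for every law of $(X,Y)$ and with probability
at least $1-e^{-\xi}$,
\[ L(t_{\mh})\le\kappa\min_{m\in\M}L(t_m)
+(1+\kappa)\Bigl(\varepsilon+11B\sqrt{d/n}\Bigr)\enspace. \]
If $\kappa=\ka$ is finite, the same bound holds for $n^{-1}\sum_iL(\gh_i)$ in
Algorithm~\ref{alg.agg}.
\end{theorem}

By uniform continuity, \eqref{eq.mod} holds for every $\varepsilon>0$ with some
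$B$. The remainder can therefore be made to vanish whenever $\ln M=o(n)$. For a
Lipschitz loss one takes $\varepsilon=0$. Together, Theorems~\ref{thm.lower}
and~\ref{thm.upper} show that \emph{$\ks$ and $\ka$ are the optimal leading
constants, for every loss satisfying \textbf{(Al)}}.

\subsection{Main theoretical and practical consequences}

\subsubsection{When is efficiency possible?}

\begin{theorem}\label{thm.bregman}
Under \textbf{(Al)}, the following statements are equivalent.
\begin{enumerate}
\item[(a)] $\ka=1$.
\item[(b)] $\ks=1$.
\item[(c)] $\ell(u,w)=F(w)-F(u)-F'(u)(w-u)$ for a strictly convex $C^1$ function
$F$.
\item[(d)] There is a bounded Borel contrast $\gamma$ such that
$L(t)=\E\gamma(t(X),Y)-\E\gamma(s(X),Y)$ for every $t$ and every law of $(X,Y)$.
\end{enumerate}
\end{theorem}

The implication from (a) to (c) is a version of a classical characterization of
Bregman divergences \citep{Sav71,BGW05}. The new point is its statistical meaning,
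given by Theorem~\ref{thm.lower}. Among our losses, those of the general
prediction framework of \citet[Section~3.5]{AM09} are the only ones for which
\emph{any} procedure can be efficient.

\subsubsection{$L^p$ losses}

\begin{theorem}\label{thm.Lp}
Let $\ell(u,w)=|u-w|^p$ with $1\le p<\infty$, and assume \textbf{(Ab)}.
\begin{enumerate}
\item[(i)] If $p=1$, then $\ka=2$ and $\ks=3$. If $p>1$, then
\begin{equation}\label{eq.franchetti}
\ka=\max_{0\le\alpha\le1}\bigl(\alpha^{p-1}+(1-\alpha)^{p-1}\bigr)
\bigl(\alpha^{\frac1{p-1}}+(1-\alpha)^{\frac1{p-1}}\bigr)^{p-1}\enspace.
\end{equation}
For $p\ne2$ we have $1<\ka\le\ks\le3^{|p-2|}$.
\item[(ii)] For every $\varepsilon\in(0,1]$, there is a certificate for which
Algorithm~\ref{alg.sel} satisfies, with probability at least $1-e^{-\xi}$,
\[ \norm{t_{\mh}-s}_p^p\le(\ks+\varepsilon)\min_{m\in\M}\norm{t_m-s}_p^p
+\frac{B_p}{\varepsilon}\Bigl(\frac dn\Bigr)^{\min(p,2)/2}\enspace, \]
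where $B_p$ depends only on $p$. The same holds for the output $\st$ of
Algorithm~\ref{alg.agg}, with $\ka$ in place of $\ks$.
\end{enumerate}
\end{theorem}

In terms of norms, the optimal constant for selection is at most $3^{|1-2/p|}$,
to be compared with the constant $3$ of \citet{Gol09}. The number $\ka^{1/p}$ is
the norm of the centering operator on $L^p$, and \eqref{eq.franchetti} is due to
\citet{Fra90}; see also \citet{Mor09}. In (ii), $\phi(u,g)$ is a multiple of
$|u-g|^p$ before interpolation. The rule thus selects the candidate closest to
the forecasts in the empirical $L^p$ distance.

\subsubsection{Density estimation}

Write $h^2(t,s)=\int(\sqrt t-\sqrt s)^2d\mu$.

\begin{theorem}\label{thm.density}
Consider the framework of Section~\ref{sec.dens}, with arbitrary densities $s$
and $(t_m)_{m\in\M}$.
\begin{enumerate}
\item[(i)] For every $\varepsilon\in(0,1]$, there is a selection rule such that,
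with probability at least $1-e^{-\xi}$,
\[ h^2(t_{\mh},s)\le\min_{m\in\M}\Bigl\{(2+\sqrt2+\varepsilon)\,h^2(t_m,s)
+\frac{B(\Delta_m+\xi)}{\varepsilon n}\Bigr\}\enspace, \]
where $B$ is a numerical constant. There is also a nonnegative estimator $\st$
that satisfies this bound with $2$ in place of $2+\sqrt2$.
\item[(ii)] Neither $2+\sqrt2$ nor $2$ can be lowered, in the sense of
Theorem~\ref{thm.lower}.
\item[(iii)] There is an estimator $\st$, which is a probability density, such
that with probability at least $1-e^{-\xi}$,
\[ \norm{\st-s}_1\le2\min_{m\in\M}\norm{t_m-s}_1+8\sqrt{d/n}\enspace. \]
\end{enumerate}
\end{theorem}

Part (i) shows that the two-candidate lower bound of \citet{MBS25} is sharp, and
that it is attained for any number of candidates. Part (iii) removes the extra
logarithmic factors from the bound of \citet{BBEKM21}.

\subsubsection{Bin-width and bandwidth selection}

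In Theorem~\ref{thm.lower}, the bad regression function depends on $n$. The
obstruction persists for one fixed function, and for the usual families of
estimators computed from the whole sample.

Let $\widehat s_D$ be the regressogram on the regular partition of $[0,1]$ into
$D$ cells, set to $0$ on empty cells. Let $K$ be a symmetric probability density
on $\R$ with compact support and bounded variation. Put $K_h=h^{-1}K(\cdot/h)$
and $\widehat s_{n,h}=n^{-1}\sum_iK_h(\cdot-X_i)$.

\begin{theorem}\label{thm.fixed}
\begin{enumerate}
\item[(i)] Let $X$ be uniform on $[0,1]$, $Y\in\{0,1\}$, and let $\ka$ be the
constant of the loss $|u-w|^p$, $p\ge1$. For every sequence of estimators
$(\st_n)$, there is a regression function $s$ with values in $[1/4,3/4]$ such
that, for every $C<\ka$,
\[ \E\norm{\st_n-s}_p^p>C\inf_{D\ge1}\E\norm{\widehat s_D-s}_p^p
\qquad\text{for infinitely many }n\enspace. \]
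\item[(ii)] In density estimation on $\R$,
\[ \min_{(\st_n)}\ \sup_{s}\ \limsup_{n\to\infty}\
\frac{\E\norm{\st_n-s}_1}{\inf_{h>0}\E\norm{\widehat s_{n,h}-s}_1}=2\enspace, \]
where the minimum is over all sequences of estimators and the supremum is over
all densities.
\end{enumerate}
In both cases, the lower bound holds for a residual set of functions $s$ in the
$L^1$ topology.
\end{theorem}

By (i), the asymptotic optimality that \citet{AM09} prove for regressograms
cannot hold for all regression functions in any other $L^p$. By (ii), the
constant $3$ of \citet{DL96} cannot be brought below $2$, whatever the bandwidth
selector.

\section{Conclusion}

Efficient model selection depends on the unknown function entering differences
of losses linearly. When it does not, the optimal leading constant is the least
$C$ for which a linear upper bound such as \eqref{eq.S} exists. Either this bound
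exists, and sequential forecasts turn it into an oracle inequality, or a cycle
violates \eqref{eq.ks}, and the cycle can be hidden from the data.

Some questions remain. Our upper bounds treat data-dependent candidates by sample
splitting; Theorem~\ref{thm.fixed}(ii) shows that this costs nothing for kernel
estimators in $L^1$, but we do not prove it in general. The constant $\ks$ is
optimal for bounds in probability, and randomized selection may do better in
expectation \citep{MS08}. Finally, for estimators that must be of the form
$\widehat s_{n,\widehat h}$, the best universal constant in $L^1$ lies between
$2$ and the constant $3$ of Devroye and Lugosi, and we do not know its value.

\appendix
\section{Proofs}\label{sec.proofs}

\subsection{Conventions and two lemmas}

We write $\E_{i-1}$ for the expectation given the first $i-1$ observations. The
letters $B_p$ and $b_p$ denote positive constants depending only on $p$, whose
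values may change from line to line.

\begin{lemma}\label{lem.bet}
Let $(\zeta_i,\rho_i)_{i\le n}$ be adapted, with $\eta|\zeta_i|\le1/2$ and
$\eta|\rho_i|\le1/2$. With probability at least $1-e^{-\xi}$,
\[ \sum_{i=1}^n\E_{i-1}\bigl[\zeta_i+\rho_i-4\eta(\zeta_i^2+\rho_i^2)\bigr]
\le\sum_{i=1}^n\rho_i+\frac1\eta\Bigl(\sum_{i=1}^n\ln(1+\eta\zeta_i)+\xi\Bigr)\enspace. \]
\end{lemma}

\begin{proof}
For $|a|,|b|\le1/2$,
\[ \frac{e^{-b}}{1+a}\le(1-b+b^2)(1-a+2a^2)\le1-a-b+4(a^2+b^2)\enspace. \]
Let $e_i$ be the $i$th term on the left-hand side of the lemma. Then
$\E_{i-1}[e^{-\eta\rho_i}/(1+\eta\zeta_i)]\le1-\eta e_i\le e^{-\eta e_i}$. Hence
$\prod_ie^{\eta(e_i-\rho_i)}/(1+\eta\zeta_i)$ has expectation at most $1$, and
Markov's inequality concludes.
\end{proof}

The next lemma applies both to binary regression with $X$ uniform on $[0,1]$ and
to density estimation on $\R$.

\begin{lemma}\label{lem.hide}
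Let $\bar s$ be a regression function (or a density) that is constant on each of
the disjoint bounded intervals $J_1,\dots,J_k$. Let $W_j\ge0$ be bounded, at most
$1$ in regression, with mean equal to the value of $\bar s$ on $J_j$. For every
$n$ and $\tau>0$, there is a random regression function (or density) $s_U$ with
two properties.
\begin{enumerate}
\item[(a)] For every $U$, $s_U=\bar s$ outside the intervals, and on $J_j$ it has
the law of $W_j$ under the normalized Lebesgue measure.
\item[(b)] The law of the sample under $s_U$, averaged over $U$, is within total
variation distance $\tau$ of its law under $\bar s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut each $J_j$ into $N$ equal cells, and identify each cell with the circle
$[0,1)$. On a cell of $J_j$, let $s_U$ be the quantile function of $W_j$ rotated
by a uniform angle, with independent angles in different cells. This gives (a).
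Moreover $\E_Us_U(x)=\bar s(x)$, and the values in different cells are
independent.

In both models the likelihood is a product of factors affine in $s(X_i)$. So the
averaged likelihood equals the likelihood under $\bar s$ on the event that no
cell contains two of the $X_i$. The probability of this event under $\bar s$
tends to one as $N\to\infty$, which gives (b).
\end{proof}

We say that $s_U$ \emph{hides} $W_j$ in $J_j$.

\subsection{Proof of Proposition~\ref{pro.algo}}

Let $g=\gh_i(x)$. By continuity, $S_i(x,g)=0$ if $0<g<1$, $S_i(x,g)\le0$ if
$g=0$, and $S_i(x,g)\ge0$ if $g=1$. Thus $S_i(x,g)(y-g)\le0$ for every
$y\in[0,1]$. At round $i$ the total capital changes by
$\eta S_i(X_i,\widehat Y_i)(Y_i-\widehat Y_i)\le0$. All capitals are positive, so
each of them stays below $1$.

Let $m'$ attain the minimum in the bound; it is deterministic. For $m\in\M$, put
\[ \zeta_i=\lambda\bigl(t_m(X_i),t_{m'}(X_i),\widehat Y_i\bigr)(Y_i-\widehat Y_i)\enspace,
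\qquad \rho_i=\phi\bigl(t_m(X_i),\widehat Y_i\bigr)-\phi\bigl(t_{m'}(X_i),\widehat Y_i\bigr)\enspace. \]
The bound on the capital gives $\sum_i\ln(1+\eta\zeta_i)\le\Delta_m+\Delta_{m'}$.
The function $\gh_i$ depends only on the past, $\E[Y_i\mid X_i]=s(X_i)$, and
$|Y_i-\widehat Y_i|\le1$. Hence \eqref{eq.S}, applied with $w=s(X_i)$ and
$g=\widehat Y_i$, gives
\[ \E_{i-1}\bigl[\zeta_i+\rho_i-4\eta(\zeta_i^2+\rho_i^2)\bigr]\ge L(t_m)-CL(t_{m'})-r\enspace. \]
Apply Lemma~\ref{lem.bet} with $\xi+\Delta_m$ and take a union bound. With
probability at least $1-e^{-\xi}$, for all $m$,
\[ L(t_m)-CL(t_{m'})-r\le\frac1n\sum_i\rho_i+\frac{2\Delta_m+\Delta_{m'}+\xi}{\eta n}\enspace. \]
For $m=\mh$, step 3 gives
$n^{-1}\sum_i\rho_i+2\Delta_{\mh}/(\eta n)\le2\Delta_{m'}/(\eta n)$. This proves
the first bound.

For the second, take $\rho_i=0$ and
$\zeta_i=\lambda(t_{m'}(X_i),\widehat Y_i)(Y_i-\widehat Y_i)$. Then
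$\sum_i\ln(1+\eta\zeta_i)\le\Delta_{m'}$, and \eqref{eq.A} gives
$\E_{i-1}[\zeta_i-4\eta\zeta_i^2]\ge L(\gh_i)-CL(t_{m'})-r$. Apply
Lemma~\ref{lem.bet} once. \qed

\subsection{Proof of Theorem~\ref{thm.upper}}\label{pr.upper}

Fix $g$, and use the notation of Section~\ref{sec.cert}.

\paragraph{The potential.}
By \eqref{eq.ks}, the sum of $H_g$ along any cycle is nonpositive. Closing a
chain in \eqref{eq.phi} gives $H_g(g,u)+\phi(u,g)\le0$. Taking $W\equiv g$ in the
definition of $H_g$, we obtain
\begin{equation}\label{eq.sandwich}
\ell(u,g)\le H_g(u,g)\le\phi(u,g)\le-H_g(g,u)\le\kappa\,\ell(u,g)\enspace.
\end{equation}
So $\phi(\cdot,g)$ is finite. It is lower semicontinuous, as a supremum of
continuous functions. Adding one link at the start of a chain gives
$\phi(u,g)\ge H_g(u,v)+\phi(v,g)$. In other words,
\begin{equation}\label{eq.ED}
\E D(W)\le0\qquad\text{whenever }\E W=g\enspace.
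\end{equation}
For aggregation, \eqref{eq.ED} is \eqref{eq.ka}.

\paragraph{The slope.}
Applying \eqref{eq.ED} to variables with at most two values gives $D(g)\le0$ and
\begin{equation}\label{eq.slope}
\frac{D(w_+)}{w_+-g}\le\lambda^*\le\frac{D(w_-)}{w_--g}
\qquad\text{for all }w_-<g<w_+\enspace.
\end{equation}
At $g=0$ or $g=1$, only one of these inequalities is meaningful, and it holds by
definition. The function $\lambda^*$ is Borel in $(u,v)$, because the supremum in
\eqref{eq.lambda} can be taken over rational $w$.

Put $B'=(1+\kappa)B$ and $\varepsilon'=(1+\kappa)\varepsilon$, and let $\lambda$
be $\lambda^*$ truncated to $[-B',B']$. We claim that
\begin{equation}\label{eq.Dlin}
D(w)\le\lambda\,(w-g)+\varepsilon'\qquad\text{for all }w\enspace.
\end{equation}
If $|\lambda^*|\le B'$, this is \eqref{eq.slope}. If $\lambda^*>B'$, then
\eqref{eq.slope} gives $D(w)\le B'(w-g)$ for $w<g$, and \eqref{eq.mod} gives
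$D(w)\le D(g)+\varepsilon'+B'(w-g)$ for $w\ge g$. The case $\lambda^*<-B'$ is
symmetric.

\paragraph{Conclusion.}
The theorem is trivial if $d>n$, so assume $d\le n$. Take $\Delta_m=\ln M$ and
$\eta=\sqrt{d/n}/(2B')$. We have $|\lambda|\le B'$, and $|\rho|\le B'$ by
\eqref{eq.sandwich}. Hence \eqref{eq.Dlin} is a certificate with $C=\kappa$ and
$r=\varepsilon'+4B'\sqrt{d/n}$. Make it continuous at a cost of at most
$B'\sqrt{d/n}$. Proposition~\ref{pro.algo} adds at most
$3d/(\eta n)=6B'\sqrt{d/n}$. \qed

\subsection{Proof of Theorem~\ref{thm.lower}}

(i) Take $(u_j,W_j)_{j\in\mathbb Z/k\mathbb Z}$, with common mean $g$, for which
the left-hand side of \eqref{eq.ks} exceeds the right-hand side by $k\delta_0>0$.
Cut $[0,1]$ into $k$ equal intervals $J_j$. For $m\in\mathbb Z/k\mathbb Z$, let
$t_m=u_{j+m}$ on $J_j$.

Under $\bar s\equiv g$, the rule selects some index $m-1$ with probability at
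least $1/k$. Let $s_U$ hide $W_{j+m}$ in $J_j$, with $\tau=1/(2k)$. For every
$U$,
\[ L(t_{m-1})=\frac1k\sum_j\E\,\ell(u_{j-1},W_j)\enspace,\qquad
L(t_m)=\frac1k\sum_j\E\,\ell(u_j,W_j)\enspace, \]
so $L(t_{m-1})=CL(t_m)+\delta_0$. For some $U$, the rule selects $m-1$ with
probability at least $1/(2k)$. Take $\delta=\min\{\delta_0,1/(2k)\}$.

(ii) Take $W$ with mean $g$, and $v$, such that
$\delta_0:=\E\,\ell(g,W)-C\,\E\,\ell(v,W)>0$. The candidates are the constants
$g$ and $v$. By \textbf{(Al)} and compactness, there is $B$ such that
\[ \ell(u,w)\ge\ell(g,w)-\delta_0/4-B\,\ell(u,g)\qquad\text{for all }u,w\enspace. \]
Let $e$ be the risk of $\st$ under $\bar s\equiv g$, where the best candidate has
zero loss. Let $s_U$ hide $W$ in $[0,1]$, with $\tau B\max\ell\le\delta_0/4$.
Averaged over $U$, the risk under $s_U$ is at least
\[ \E\,\ell(g,W)-\delta_0/2-Be=C\,\E\,\ell(v,W)+\delta_0/2-Be\enspace. \]
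One of $e$ and $\delta_0/2-Be$ is at least $\delta:=\delta_0/(2+2B)$. \qed

\subsection{Proof of Theorem~\ref{thm.bregman}}

If (c) holds, then (d) holds with $\gamma=\ell$. If (d) holds, take $X$ constant
and $Y$ Bernoulli. Then $\ell(u,w)=(1-w)\gamma(u,0)+w\gamma(u,1)+F(w)$ for some
function $F$. The two sums in \eqref{eq.ks} are therefore equal, which gives (b).
Since $\ka\le\ks$, (b) implies (a).

Assume (a), so that $\E W$ minimizes $u\mapsto\E\,\ell(u,W)$ for every $W$. Let
$W$ have mean $g$. Fix $z\in\{0,1\}$ and put $g_\theta=(1-\theta)g+\theta z$. The
function
\[ G_W(\theta):=\min_u\bigl\{(1-\theta)\E\,\ell(u,W)+\theta\,\ell(u,z)\bigr\} \]
is concave on $[0,1]$, and the minimum is attained at $g_\theta$. Hence
$\ell(g_\theta,z)-\E\,\ell(g_\theta,W)$ is a supergradient at $\theta$. It is
continuous in $\theta$, so it is the derivative.

Let $W'$ also have mean $g$, and put
$q(\theta)=\E\,\ell(g_\theta,W)-\E\,\ell(g_\theta,W')$. Then
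$G_W-G_{W'}=(1-\theta)q$ and $(G_W-G_{W'})'=-q$, so $q$ is constant. Using both
values of $z$, we see that $\E\,\ell(u,W)-\E\,\ell(u,W')$ does not depend on $u$.
With $W\equiv w$ and $W'$ Bernoulli of mean $w$, this reads
\[ \ell(u,w)=F(w)+(1-w)\ell(u,0)+w\,\ell(u,1) \]
for some function $F$. By \textbf{(Al)}, $F$ has at each $u$ a supporting line
that touches it only at $u$, with the continuous slope $\ell(u,0)-\ell(u,1)$.
This is (c). \qed

\subsection{Proof of Theorem~\ref{thm.Lp}}

By affine invariance, \eqref{eq.ka} and \eqref{eq.ks} hold with the same
constants for real $u_j$, $v$ and bounded real random variables.

(i) Put $Z_j=W_j-u_j$. Then $W_j-u_{j-1}=(TZ)_j$, where
\[ (TZ)_j:=Z_j-\E Z_j+\E Z_{j-1}\enspace. \]
The linear map $T$ is an isometry of $L^2$, and has norm at most $3$ on $L^1$ and
on $L^\infty$. By the Riesz--Thorin theorem, $\ks^{1/p}\le3^{|1-2/p|}$.

For $p=1$, the triangle inequality gives $\ka\le2$. Take $v=0$ and $W$ Bernoulli
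with mean $\theta\to0$. Then \eqref{eq.ka} gives $\ka\ge2$, and the cycle of
length two that follows Definition~\ref{def.kappa} gives $\ks\ge3$.

For $p>1$, the argument leading to \eqref{eq.slope} shows that it suffices to
check \eqref{eq.ka} for two-valued $W$. If $W$ is Bernoulli with mean
$\alpha=1-\beta$, then
\[ \E|W-\alpha|^p=\alpha\beta(\alpha^{p-1}+\beta^{p-1})\enspace,\qquad
\min_v\E|W-v|^p=\frac{\alpha\beta}{(\alpha^{1/(p-1)}+\beta^{1/(p-1)})^{p-1}}\enspace. \]
This proves \eqref{eq.franchetti}. When $p\ne2$ and $0<\alpha<1/2$, the unique
minimizer $v$ differs from $\alpha$, so $\ka>1$.

(ii) Assume $d\le n$, the other case being trivial. Translate so that $g=0$ and
$|u|,|v|\le1$, and put $R=|u|+|v|$. Carry out the construction
\eqref{eq.phi}--\eqref{eq.lambda} on the whole real line, with bounded $W$. It
commutes with dilations and with the change of sign. So $\phi(u,0)=c|u|^p$, and
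$1\le c\le\kappa$ by \eqref{eq.sandwich}. By \eqref{eq.slope},
\[ |u-w|^p-\kappa|v-w|^p\le c(|u|^p-|v|^p)+\lambda^*w\qquad\text{for all real }w\enspace. \]
Taking $w=\pm R$ gives $|\lambda^*|\le B_pR^{p-1}$. When $R=0$, we may set
$\lambda^*=0$.

By convexity, $|v|^p-|v-w|^p\le p\sgn(v)|v|^{p-1}w$. Add $\varepsilon$ times this
inequality, and add $\frac\varepsilon2(|u|^p-|v|^p)$ to both sides. Since
$|u|^p+|v|^p\ge2^{1-p}R^p$, we get
\[ |u-w|^p-(\kappa+\varepsilon)|v-w|^p+\varepsilon2^{-p}R^p\le\rho+\lambda w\enspace, \]
with $\rho=(c+\varepsilon/2)(|u|^p-|v|^p)$ and $|\lambda|+|\rho|\le B_pR^{p-1}$.

Let $R_0=\sqrt{d/n}$ and $\eta=b_p\,\varepsilon R_0^{(2-p)_+}$. If $p\ge2$, then
$R^{2p-2}\le2^{p-2}R^p$. If $p<2$, then $R_0^{2-p}R^{2p-2}\le R^p+R_0^p$. For
small $b_p$ we therefore have a certificate with $C=\kappa+\varepsilon$ and
$r=\varepsilon R_0^p$. Make it continuous and apply Proposition~\ref{pro.algo},
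noting that $d/(\eta n)=R_0^{\min(p,2)}/(b_p\varepsilon)$.

For aggregation, repeat the argument with $u=0$, $c=0$ and $\kappa=\ka$, without
adding the last term to both sides, so that $\rho=0$. \qed

\subsection{Proof of Theorem~\ref{thm.density}}\label{pr.density}

\paragraph{Two pointwise inequalities.}
Let $\kappa=2+\sqrt2$ and $\varphi(a)=\max\{(a-1)^2,\,a^2-\sqrt2\}$ for $a\ge0$.
Since $\kappa(a-1)^2-(a^2-\sqrt2)=(1+\sqrt2)(a-\sqrt2)^2$, we have
\begin{equation}\label{eq.varphi}
(a-1)^2\le\varphi(a)\le\kappa(a-1)^2\enspace,\qquad
a^2-\sqrt2\le\varphi(a)\le a^2+1\enspace.
\end{equation}
For $a,b\ge0$, put $q=\kappa b-a$, $\bar q=\min(q_+,10)$ and
$\lambda_0=\bar q+1-\kappa$. We claim that, for all $z\ge0$,
\begin{equation}\label{eq.Hsel}
(a-z)^2-\kappa(b-z)^2\le\varphi(a)-\varphi(b)+\lambda_0(z^2-1)\enspace.
\end{equation}
The left-hand side minus the right-hand side equals $A+2qz-\bar qz^2+\bar q$,
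where
\[ A:=a^2-\varphi(a)+\varphi(b)-\kappa b^2+1-\kappa\le-(\kappa-1)b^2 \]
by the second part of \eqref{eq.varphi}. There are three cases.
\begin{itemize}
\item If $q\le0$, the difference is at most $A\le0$.
\item If $0<q\le10$, it is largest at $z=1$, where it is nonpositive by the first
part of \eqref{eq.varphi}.
\item If $q>10$, it is at most $A+q^2/10+10\le A+q^2/5\le(\kappa^2/5-\kappa+1)b^2\le0$.
\end{itemize}
For aggregation, put $q=2b-1$, $\bar q=\min(q_+,3)$ and $\lambda_0=\bar q-1$. Then
\begin{equation}\label{eq.Hagg}
(1-z)^2-2(b-z)^2\le\lambda_0(z^2-1)\enspace.
\end{equation}
Indeed, the difference is $-2b^2+2qz-\bar qz^2+\bar q$. It is at most $-2b^2$ if
$q\le0$, at most $-2(b-1)^2$ if $0<q\le3$, and at most $(10-4b-2b^2)/3<0$ if
$q>3$.

\paragraph{Room for the variance.}
With $\lambda_1=\min(b-1,1)$, we have
\begin{equation}\label{eq.Hslack}
\tfrac12(b-1)^2\le(b-z)^2+\lambda_1(z^2-1)\enspace.
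\end{equation}
For $b\le2$ the right-hand side equals $(b-1)^2+b(z-1)^2$, and for $b>2$ it is at
least $b^2/2-1$. Put $e=\varepsilon/5$, $\lambda=\lambda_0+4e\lambda_1$ and
$\varphi_e(a)=\varphi(a)+e(a-1)^2$. Adding $4e$ times \eqref{eq.Hslack} to
\eqref{eq.Hsel} gives
\[ (a-z)^2-(\kappa+\varepsilon)(b-z)^2+eV\le\varphi_e(a)-\varphi_e(b)+\lambda(z^2-1)\enspace, \]
where $V=(a-1)^2+(b-1)^2+(b-z)^2$.

The function $\lambda$ is bounded by $9$, is Lipschitz in $(a,b)$, and vanishes at
$(1,1)$. Since $z\le1+|b-1|+|b-z|$, it follows that $\lambda^2(z^2+1)\le B_0V$ for
a numerical constant $B_0$. Now substitute $a=\sqrt{u/g}$, $b=\sqrt{v/g}$,
$z=\sqrt{w/g}$ and $\phi(u,g)=g\,\varphi_e(a)$, and multiply by $g$. With
$\ell(u,w)=(\sqrt u-\sqrt w)^2$ and $\eta$ a small numerical multiple of
$\varepsilon$, we obtain
\begin{equation}\label{eq.Hcert}
\ell(u,w)-(\kappa+\varepsilon)\ell(v,w)+720\,\eta\lambda^2(w+g)
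\le\phi(u,g)-\phi(v,g)+\lambda\,(w-g)\enspace.
\end{equation}
For fixed $(u,v)$, both $\lambda$ and $\phi$ have limits as $g\downarrow0$. These
limits define them at $g=0$, and \eqref{eq.Hcert} persists there. Starting from
\eqref{eq.Hagg} instead gives \eqref{eq.Hcert} with $u=g$, $\kappa=2$ and
$\phi=0$. In both cases, $\lambda\le-1$ whenever $g>0$ and $g\ge9v$.

\paragraph{Proof of (i).}
Run the algorithm of Section~\ref{sec.dens}. At round $i$, let $\bar t$ be the
average of the densities $t_{m'}$ under the normalized capitals. Suppose $g>0$
and $g\ge90\,\bar t(x)$. By Markov's inequality, the indices with
$t_{m'}(x)>g/9$ carry at most one tenth of the capital, so $S_i(x,g)\le0$. Hence
$\gh_i$ is well defined, $\gh_i\le90\,\bar t$, and $\int\gh_i\,d\mu\le90$.

Moreover $S_i(x,\gh_i(x))\le0$, with equality where $\gh_i(x)>0$. The total
capital changes by
$\eta\bigl(S_i(X_i,\gh_i(X_i))-\int S_i(\cdot,\gh_i)\,\gh_i\,d\mu\bigr)$, so it
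does not increase.

For a pair $(m,m')$, let $\psi_i=\lambda(t_m,t_{m'},\gh_i)$ and
$\zeta_i=\psi_i(X_i)-\int\psi_i\gh_i\,d\mu$. Then $|\zeta_i|\le9\cdot91$, so
$\eta|\zeta_i|\le1/2$ for our choice of $\eta$. By the Cauchy--Schwarz inequality,
\[ \E_{i-1}\zeta_i=\int\psi_i(s-\gh_i)\,d\mu\enspace,\qquad
\E_{i-1}\zeta_i^2\le180\int\psi_i^2(s+\gh_i)\,d\mu\enspace. \]
Let $\Phi_m=n^{-1}\sum_i\int\phi(t_m,\gh_i)\,d\mu$, and fix the best index $m'$.
Integrate \eqref{eq.Hcert} and apply Lemma~\ref{lem.bet} with $\rho_i=0$ and
$\xi+\Delta_m$. With probability at least $1-e^{-\xi}$, for all $m$,
\[ h^2(t_m,s)-(\kappa+\varepsilon)h^2(t_{m'},s)
\le\Phi_m-\Phi_{m'}+\frac{2\Delta_m+\Delta_{m'}+\xi}{\eta n}\enspace. \]
Take $m=\mh$ and conclude as in Proposition~\ref{pro.algo}. Aggregation is
identical, using the convexity of $h^2(\cdot,s)$.

\paragraph{Proof of (ii).}
Let $W$ equal $1/\theta$ with probability $\theta$, and $0$ otherwise. For
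selection, take the cycle $(u_0,W_0)=(2,1)$, $(u_1,W_1)=(0,W)$. The ratio of the
two sums in \eqref{eq.ks} is
\[ \frac{4-2\sqrt{2\theta}}{4-2\sqrt2}\longrightarrow2+\sqrt2\qquad\text{as }\theta\to0\enspace. \]
The two candidates built in the proof of Theorem~\ref{thm.lower}(i) are then
probability densities on $[0,1]$, and that proof applies unchanged.

For aggregation, let $\bar s\equiv1$ on $[0,1]$, and let $s_U$ hide $W$ in
$[0,\beta]$. The candidates are $\bar s$ and the uniform density $t$ on
$[\beta,1]$. We have
\[ h^2(\bar s,s_U)=2\beta(1-\sqrt\theta)\enspace,\qquad
h^2(t,s_U)=\beta+(1-\sqrt{1-\beta})^2\enspace, \]
and the ratio tends to $2$ as $\beta,\theta\to0$. Let $e$ be the risk of $\st$
under $\bar s$. We have
$h(\st,s_U)\ge h(\bar s,s_U)-\min\{h(\st,\bar s),\sqrt2\}$. So the square root of
the risk under $s_U$, averaged over $U$, is at least
$h(\bar s,s_U)-\sqrt{e+2\tau}$. For $C<2$ and small $\delta$, either $e\ge\delta$
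or this risk exceeds $Ch^2(t,s_U)+\delta$.

After rescaling, the same variables show that $\ks\ge2+\sqrt2$ and $\ka\ge2$ for
this loss on $[0,1]$. Averaging \eqref{eq.Hsel} and \eqref{eq.Hagg} gives the
reverse inequalities, as announced in Section~\ref{sec.frame}.

\paragraph{Proof of (iii).}
Assume $d\le n$, the other case being trivial. Take $\eta=\frac14\sqrt{d/n}$, and
start from $\pi_m=1/M$. At round $i$, let $Q_\alpha(x)$ be the lower
$\alpha$-quantile of the numbers $t_m(x)$ under the probability vector $\pi$.

The map $\alpha\mapsto Q_\alpha$ is a nondecreasing step function, and
$\int_0^1Q_\alpha\,d\alpha=\sum_m\pi_mt_m$ has integral $1$. So, for some
$\alpha\in(0,1)$, a convex combination $\gh_i$ of $Q_\alpha$ and $Q_{\alpha+}$ is
a probability density. At every $x$,
\[ \pi\{m:t_m(x)<\gh_i(x)\}\le\alpha\le\pi\{m:t_m(x)\le\gh_i(x)\}\enspace. \]
Put $\psi_m(x)=\sgn(t_m(x)-\gh_i(x))$ when $t_m(x)\ne\gh_i(x)$. Give the other
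indices a common value in $[-1,1]$ such that $\sum_m\pi_m\psi_m(x)=1-2\alpha$,
which the last display allows.

Multiply $\pi_m$ by $1+\eta\zeta_{m,i}$, where
$\zeta_{m,i}=\psi_m(X_i)-\int\psi_m\gh_i\,d\mu$ lies in $[-2,2]$. Since $\gh_i$ is
a density, $\sum_m\pi_m\zeta_{m,i}=0$. So $\pi$ remains a probability vector, and
$\sum_i\ln(1+\eta\zeta_{m,i})\le\ln M$.

Distinguishing the three possible signs of $t_m-\gh_i$ shows that, pointwise,
\[ |\gh_i-s|-2|t_m-s|\le\psi_m\,(s-\gh_i)\enspace. \]
The right-hand side has integral $\E_{i-1}\zeta_{m,i}$. For the best $m$,
Lemma~\ref{lem.bet} gives
$n^{-1}\sum_i\E_{i-1}\zeta_{m,i}\le16\eta+d/(\eta n)=8\sqrt{d/n}$. Take
$\st=n^{-1}\sum_i\gh_i$. \qed

\subsection{Proof of Theorem~\ref{thm.fixed}}

\paragraph{Lower bounds.}
We treat both cases together, with $p=1$ and $\ka=2$ in case (ii). Let
$\mathcal F$ be the set of functions $[0,1]\to[1/4,3/4]$ in case (i), and the set
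of densities in case (ii). It is complete for the $L^1$ distance. Put
$R_n(s)=(\E\norm{\st_n-s}_p^p)^{1/p}$, and let $O_n(s)$ be the infimum of the same
quantity over the regressograms, or over the kernel estimators.

The law of the sample is continuous in $s$ for total variation, and the
estimators of the family have bounded loss. So $R_n$ is lower semicontinuous and
$O_n$ is upper semicontinuous. Fix $0<C<\ka^{1/p}$ and $n_0$. The set
\[ \mathcal U:=\{s\in\mathcal F:\ R_n(s)>C\,O_n(s)\text{ for some }n\ge n_0\} \]
is open. We show that it is dense. Baire's theorem, applied to countably many
pairs $(C,n_0)$, then concludes.

Choose a bounded variable $Z$ with $\E|Z|^p=1$ and
$C':=(\E|Z-\E Z|^p)^{1/p}>C$. Choose $\delta>0$ such that
$C'-(C+1)\delta>C(1+2\delta)$. We start from a function $s_0$ in a dense subset
of $\mathcal F$.
\begin{itemize}
\item In case (i), $s_0$ is constant on the $D$ cells of a regular partition,
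with values in $(1/4,3/4)$, and $J=[0,1]$.
\item In case (ii), $s_0$ is a step density, and $J$ is an interval on which it
is a positive constant.
\end{itemize}
Cut $J$ into $2\nu$ equal blocks, with $\nu=D$ in case (i). Let $\varsigma$ be
alternately $+1$ and $-1$ on the blocks, and $0$ outside $J$. Put
$\bar s=s_0+a\varsigma\,\E Z$, and let $s_U$ hide $s_0+a\varsigma Z$ in each
block. For small $a>0$, these functions belong to $\mathcal F$ and are as close
to $s_0$ as we wish. With $\Lambda=a|J|^{1/p}$, for every $U$,
\[ \norm{s_U-s_0}_p=\Lambda\enspace,\qquad\norm{s_U-\bar s}_p=C'\Lambda\enspace. \]

Some estimator $\check s$ of the family satisfies
$(\E\norm{\check s-s_0}_p^p)^{1/p}\le\delta\Lambda$ under $\bar s$, for all large
$n$. In case (i) take $\widehat s_D$, since $\varsigma$ has mean zero on each
cell. In case (ii), choose $h$ with $\norm{K_h*s_0-s_0}_1\le\delta\Lambda/3$. Then
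choose $\nu$ so large that $\norm{K_h*(\bar s-s_0)}_1\le\delta\Lambda/3$, which is
possible because $\varsigma$ tends weakly to zero. Take
$\check s=\widehat s_{n,h}$ and use the law of large numbers in $L^1$.

In both cases $O_n(\bar s)\to0$. Fix such a large $n\ge n_0$ with
$O_n(\bar s)\le\delta\Lambda$. If $\bar s\in\mathcal U$, we are done. Otherwise
$R_n(\bar s)\le C\delta\Lambda$. Take $\tau$ small in Lemma~\ref{lem.hide}, and
apply its part (b) to the bounded variables $\norm{\check s-s_0}_p^p$ and
$\min\{\norm{\st_n-\bar s}_p,C'\Lambda\}^p$. Write $\bar\E$ for the expectation
under $s_U$, averaged over $U$. The triangle inequality gives
\[ \bigl(\bar\E\norm{\check s-s_U}_p^p\bigr)^{1/p}\le(1+2\delta)\Lambda\enspace,\qquad
\bigl(\bar\E\norm{\st_n-s_U}_p^p\bigr)^{1/p}\ge\bigl(C'-(C+1)\delta\bigr)\Lambda\enspace. \]
By the choice of $\delta$, some $s_U$ belongs to $\mathcal U$.

\paragraph{Upper bound in (ii).}
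We use two published facts, valid for every density $s$ and for our kernels. The
first is $\liminf_nn^{2/5}O_n(s)>0$ \citep{DP84}. The second is
\citep[Chapter~10]{DL01}
\[ O_{n-k}(s)\le\Bigl(1+\frac{2k}{n-k}+8\sqrt{k/n}\Bigr)O_n(s)
\qquad\text{for }1\le k\le n/2\enspace. \]
Take $k=\lfloor n/\ln n\rfloor$. The candidates are the estimators
$\widehat s_{n-k,h}$ with $h=e^{j/n}$, $|j|\le n^2$.

Bandwidths outside $[e^{-n},e^n]$ can be ignored for large $n$, because their loss
stays bounded away from zero while $O_{n-k}(s)\to0$. Indeed, the estimator is
then either uniformly small or supported by a set of vanishing measure. Since $K$
has compact support and bounded variation,
$\norm{K_h-K_{h'}}_1\le B_K|\ln(h/h')|$ for a constant $B_K$. So the best
candidate has risk at most $O_{n-k}(s)+B_K/n$.

Apply Theorem~\ref{thm.density}(iii) to the last $k$ observations, with
$\xi=\ln n$. As the loss is at most $2$,
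\[ \E\norm{\st_n-s}_1\le2\,O_{n-k}(s)+O\bigl(\ln n/\sqrt n\bigr)=(2+o(1))\,O_n(s)\enspace.\qed \]

\begin{thebibliography}{99}\small

\bibitem[Akaike(1973)]{Aka73} H. Akaike. Information theory and an extension of the maximum likelihood principle. In \emph{Second International Symposium on Information Theory}, 267--281, 1973.

\bibitem[Arlot(2019)]{Arl19} S. Arlot. Minimal penalties and the slope heuristics: a survey. \emph{J. Soc. Fr. Stat.}, 160(3):1--106, 2019.

\bibitem[Arlot and Massart(2009)]{AM09} S. Arlot and P. Massart. Data-driven calibration of penalties for least-squares regression. \emph{J. Mach. Learn. Res.}, 10:245--279, 2009.

\bibitem[Banerjee et~al.(2005)]{BGW05} A. Banerjee, X. Guo and H. Wang. On the optimality of conditional expectation as a Bregman predictor. \emph{IEEE Trans. Inform. Theory}, 51:2664--2669, 2005.

\bibitem[Baraud(2011)]{Bar11} Y. Baraud. Estimator selection with respect to Hellinger-type risks. \emph{Probab. Theory Related Fields}, 151:353--401, 2011.

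\bibitem[Baraud(2021)]{Bar21} Y. Baraud. Tests and estimation strategies associated to some loss functions. \emph{Probab. Theory Related Fields}, 180:799--846, 2021.

\bibitem[Birg\'e(2006)]{Bir06} L. Birg\'e. Model selection via testing: an alternative to (penalized) maximum likelihood estimators. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 42:273--325, 2006.

\bibitem[Birg\'e and Massart(2007)]{BM07} L. Birg\'e and P. Massart. Minimal penalties for Gaussian model selection. \emph{Probab. Theory Related Fields}, 138:33--73, 2007.

\bibitem[Bousquet et~al.(2019)]{BKM19} O. Bousquet, D. Kane and S. Moran. The optimal approximation factor in density estimation. In \emph{COLT}, 2019.

\bibitem[Bousquet et~al.(2021)]{BBEKM21} O. Bousquet, M. Braverman, K. Efremenko, G. Kol and S. Moran. Statistically near-optimal hypothesis selection. In \emph{FOCS}, 2021.

\bibitem[Devroye and Lugosi(1996)]{DL96} L. Devroye and G. Lugosi. A universally acceptable smoothing factor for kernel density estimates. \emph{Ann. Statist.}, 24:2499--2512, 1996.

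\bibitem[Devroye and Lugosi(2001)]{DL01} L. Devroye and G. Lugosi. \emph{Combinatorial Methods in Density Estimation}. Springer, 2001.

\bibitem[Devroye and Penrod(1984)]{DP84} L. Devroye and C. S. Penrod. Distribution-free lower bounds in density estimation. \emph{Ann. Statist.}, 12:1250--1262, 1984.

\bibitem[Franchetti(1990)]{Fra90} C. Franchetti. The norm of the minimal projection onto hyperplanes in $L^p[0,1]$ and the radial constant. \emph{Boll. Un. Mat. Ital. B}, 4:803--821, 1990.

\bibitem[Goldenshluger(2009)]{Gol09} A. Goldenshluger. A universal procedure for aggregating estimators. \emph{Ann. Statist.}, 37:542--568, 2009.

\bibitem[Gopalan et~al.(2022)]{GKRSW22} P. Gopalan, A. T. Kalai, O. Reingold, V. Sharan and U. Wieder. Omnipredictors. In \emph{ITCS}, 2022.

\bibitem[H\'ebert-Johnson et~al.(2018)]{HKRR18} U. H\'ebert-Johnson, M. Kim, O. Reingold and G. Rothblum. Multicalibration: calibration for the (computationally-identifiable) masses. In \emph{ICML}, 2018.

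\bibitem[Juditsky and Nemirovski(2021)]{JN21} A. Juditsky and A. Nemirovski. Aggregating estimates by convex optimization. arXiv:2107.07836, 2021.

\bibitem[Lacour et~al.(2025)]{LMR25} C. Lacour, P. Massart and V. Rivoirard. Is model selection possible for the $\ell_p$-loss? PCO estimation for regression models. Preprint, 2025.

\bibitem[Li(1987)]{Li87} K.-C. Li. Asymptotic optimality for $C_p$, $C_L$, cross-validation and generalized cross-validation: discrete index set. \emph{Ann. Statist.}, 15:958--975, 1987.

\bibitem[Mahalanabis and \v{S}tefankovi\v{c}(2008)]{MS08} S. Mahalanabis and D. \v{S}tefankovi\v{c}. Density estimation in linear time. In \emph{COLT}, 2008.

\bibitem[Mallows(1973)]{Mal73} C. L. Mallows. Some comments on $C_p$. \emph{Technometrics}, 15:661--675, 1973.

\bibitem[Modak et~al.(2025)]{MBS25} E. Modak, S. Balakrishnan and A. T. Suresh. On robust hypothesis testing with respect to Hellinger distance. Preprint, 2025.

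\bibitem[M\'ori(2009)]{Mor09} T. F. M\'ori. Sharp inequalities between centered moments. \emph{J. Inequal. Pure Appl. Math.}, 10(4), 2009.

\bibitem[Navarro and Saumard(2017)]{NS17} F. Navarro and A. Saumard. Slope heuristics and $V$-fold model selection in heteroscedastic regression using strongly localized bases. \emph{ESAIM Probab. Stat.}, 21:412--451, 2017.

\bibitem[Rockafellar(1966)]{Roc66} R. T. Rockafellar. Characterization of the subdifferentials of convex functions. \emph{Pacific J. Math.}, 17:497--510, 1966.

\bibitem[Saumard(2013)]{Sau13} A. Saumard. Optimal model selection in heteroscedastic regression using piecewise polynomial functions. \emph{Electron. J. Stat.}, 7:1184--1223, 2013.

\bibitem[Savage(1971)]{Sav71} L. J. Savage. Elicitation of personal probabilities and expectations. \emph{J. Amer. Statist. Assoc.}, 66:783--801, 1971.

\bibitem[Shibata(1981)]{Shi81} R. Shibata. An optimal selection of regression variables. \emph{Biometrika}, 68:45--54, 1981.

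\bibitem[Stone(1984)]{Sto84} C. J. Stone. An asymptotically optimal window selection rule for kernel density estimates. \emph{Ann. Statist.}, 12:1285--1297, 1984.

\bibitem[Vovk et~al.(2005)]{VTS05} V. Vovk, A. Takemura and G. Shafer. Defensive forecasting. In \emph{AISTATS}, 2005.

\bibitem[Yatracos(1985)]{Yat85} Y. G. Yatracos. Rates of convergence of minimum distance estimators and Kolmogorov's entropy. \emph{Ann. Statist.}, 13:768--774, 1985.

\end{thebibliography}
\end{document}
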